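\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\sg}{sg}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{clai}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title{The topology of entire Allen--Cahn solutions in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to diffeomorphisms of the plane, the smooth zero sets of bounded entire solutions of the planar Allen--Cahn equation: a properly embedded one-dimensional submanifold occurs if and only if it is noncompact. Every such type is realized with energy growth as close to linear as one wishes. In particular, finite topology does not imply finite Morse index, and a solution whose zero set is a single curve need not be one-dimensional. The solutions are limits of multiple-end solutions, each obtained from the previous one by gluing in distant lines. A sign lemma for four-ended solutions determines how every crossing is resolved.
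\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about bounded solutions $u:\RR^2\to\RR$ of the Allen--Cahn equation
\begin{equation}\label{eq:pde}
\Delta u=W'(u),
\end{equation}
with $W$ as in the following definition.

\begin{defi}
An \emph{even double-well potential} is a smooth function $W:\RR\to[0,\infty)$ such that:
\begin{enumerate}
\item[(H1)] the zeros of $W$ are $1$ and $-1$;
\item[(H2)] $tW'(t)<0$ when $0<|t|<1$, and $W''(0)\neq0$;
\item[(H3)] $W''$ has a positive lower bound on $\{|t|>1-\gamma\}$, for some $\gamma\in(0,1)$;
\item[(H4)] $W(-t)=W(t)$.
\end{enumerate}
\end{defi}

\begin{exam}
The choice $W(t)=\frac14(1-t^2)^2$ gives $\Delta u=u^3-u$.
\end{exam}

Entire solutions of \eqref{eq:pde} describe what a phase transition on a surface looks like near a junction. This is their role in the min-max construction of geodesics by C.~Mantoulidis \cite{Man}, and later in the work of O.~Chodosh and Mantoulidis on $p$-widths \cite{CM}. The solutions of finite Morse index are well understood at infinity. K.~Wang and J.~Wei \cite{WW} proved that they have finitely many ends and linear energy growth, so the nonconstant ones belong to the spaces $\cM_{2k}$ of $2k$-ended solutions of M.~del Pino, M.~Kowalczyk and F.~Pacard \cite{dPKP}; see \cite[Section 3]{Man}. Conversely, elements of $\cM_{2k}$ have finite index \cite{KLP}, and this index is at least $k-1$ \cite{Man}.

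In these results, having $2k$ ends is a geometric condition: the zero set must be asymptotic to $2k$ half-lines. For minimal surfaces, topology alone is enough. P.~Collin \cite{Col} showed that a properly embedded minimal surface in $\RR^3$ with finite topology and more than one end has finite total curvature, and hence finite index. W.~Meeks and H.~Rosenberg \cite{MR} showed that a simply connected one is a plane or a helicoid. It is natural to ask what restrictions \eqref{eq:pde} places on the topology of $\{u=0\}$, and whether a simple topology forces a simple solution.

We answer these questions for smooth zero sets. By a \emph{curve system} we mean a nonempty smooth one-dimensional submanifold of $\RR^2$, without boundary, which is closed as a subset. It may have infinitely many components, compact or not. We write $E(u;B_r)$ for the energy of $u$ in the disk of radius $r$ about the origin.

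\begin{theo}\label{theo:main}
For a curve system $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is not compact;
\item there are a bounded solution $u$ of \eqref{eq:pde} and a diffeomorphism $\Psi$ of $\RR^2$ with $\{u=0\}=\Psi(\Gamma)$.
\end{enumerate}
Suppose they hold, and let $F:(0,\infty)\to[1,\infty)$ be any function tending to infinity at infinity. Then $u$ can be chosen to have $0$ as a regular value, to have infinite Morse index, and to satisfy
\[ E(u;B_r)\leq r\,F(r)\quad\text{for all large } r. \]
\end{theo}

The theorem prescribes the whole zero set; there are no additional components. The energy of any nonconstant solution grows at least linearly, so these solutions exceed the least possible growth by an arbitrarily slow factor. In particular they are close to $\pm1$ on most of the plane.

\begin{coro}
For each $k\geq1$, equation \eqref{eq:pde} has a solution of infinite Morse index whose zero set consists of exactly $k$ disjoint properly embedded lines, and whose energy in $B_r$ is at most $r\log\log r$ for large $r$. For $k=1$, this is a solution with two nodal domains that is not one-dimensional.
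\end{coro}

Thus the analogue of Collin's theorem fails for every number of ends. The finite stages of the construction also give a statement about solutions of finite index.

\begin{theo}\label{theo:finite}
Every compact curve system is, up to a diffeomorphism of $\RR^2$, the union of all compact components of the zero set of a solution of \eqref{eq:pde} with finite Morse index.
\end{theo}

The closest earlier result on prescribed topology is due to A.~Enciso and D.~Peralta-Salas \cite{EPS}. In dimensions at least four, they realize finitely many given compact hypersurfaces as components of the zero set of an infinite-index solution. The rest of the zero set is not prescribed there. For linear equations, eigenfunctions with unexpectedly few nodal domains go back to A.~Stern and H.~Lewy \cite{Lew}.

Our analytic tool is a version of the end-to-end construction of M.~Kowalczyk, Y.~Liu, F.~Pacard and J.~Wei \cite{KLPW}, which was inspired by M.~Traizet \cite{Tra}. They place four-ended solutions at the crossings of a dilated generic arrangement of lines. The use of these building blocks, at generic angles, is theirs. We need a version that keeps a given solution fixed at the center and that can be iterated. Reaching an arbitrary topology through infinitely many small modifications is a familiar scheme for minimal surfaces; see \cite{FMM}.

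\begin{rema}
The results here concern entire solutions in two dimensions only. They yield no new closed geodesics, and we do not treat the corresponding question in $\RR^n$, $n\geq3$. We also do not decide which curve systems occur with exactly linear energy growth.
\end{rema}

The proof of Theorem \ref{theo:main} has four parts.
\begin{enumerate}
\item We find four-ended solutions whose nodal curves bound the two \emph{obtuse} sectors (Section \ref{sec:four}).
\item We show that distant lines can be added to any nondegenerate element of $\cM_{2k}$, with every new crossing resolved in this way (Section \ref{sec:gluing}).
\item One new line creates a nodal arc. Two suitably placed lines join two adjacent ends, but create three unwanted arcs. We show that these two moves generate every noncompact curve system, because the unwanted arcs can be absorbed at later stages (Section \ref{sec:tangles}).
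\item We perform the moves at rapidly increasing scales and pass to the limit (Section \ref{sec:construction}).
\end{enumerate}

\section{Background}

\subsection{Notation}

We write $B_r(p)$ for the open disk of radius $r$ about $p$, and $B_r=B_r(0)$. The heteroclinic solution $H:\RR\to(-1,1)$ is defined by $H'=\sqrt{2W(H)}$ and $H(0)=0$, and
\[ \sigma=\int_\RR (H')^2=\int_{-1}^1\sqrt{2W}. \]
Given an oriented line, $s$ denotes arclength along it and $t$ the signed distance from it.

\subsection{Variational structure}

The energy and the Jacobi operator of $u$ are
\[ E(u;\Omega)=\int_\Omega \tfrac12|\nabla u|^2+W(u),\qquad L_u=-\Delta+W''(u). \]
The Morse index is the supremum of the dimensions of the subspaces of $C_c^\infty(\RR^2)$ on which $L_u$ is negative definite. A bounded solution has $|u|\leq1$, with strict inequality unless $u\equiv\pm1$. We use two standard facts about bounded solutions; see \cite[Section 2]{Gui}. First, $1-u^2$ and $|\nabla u|$ decay exponentially in the distance from $\{u=0\}$. Second, $r^{-1}E(u;B_r)$ is nondecreasing in $r$, by a theorem of L.~Modica.

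\subsection{The spaces $\cM_{2k}$}

A solution $u$ belongs to $\cM_{2k}$ if there are $2k$ half-lines with distinct directions, called its \emph{ends}, with the following property. Let $u_\lambda$ be obtained by patching the functions $H_j=\pm H(t_j)$ associated with the ends, with alternating signs, by a partition of unity. Then $u-u_\lambda\in W^{2,2}(\RR^2)$; see \cite[Definition 2.2]{dPKP}. We call $u$ \emph{nondegenerate} if $L_u$ has no nonzero exponentially decaying element in its kernel.

Fix cutoffs $\chi_j$, homogeneous of degree zero, equal to $1$ on a narrow sector about the $j$-th end and supported in a slightly wider one. Fix a cutoff $\beta$ that vanishes on $B_1$ and equals $1$ outside $B_2$. We say that $\varphi$ has \emph{affine asymptotics} $(\alpha_1,\ldots,\alpha_{2k})$ if the $\alpha_j$ are affine functions and
\begin{equation}\label{eq:affine}
\varphi=v+\sum_j\beta\chi_j\,\alpha_j(s_j)H'(t_j),\qquad e^{\delta_0\sqrt{1+|x|^2}}v\in W^{2,2}(\RR^2).
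\end{equation}
Here $\delta_0>0$ is a small constant depending on $u$ and the cutoffs. We let $\|\varphi\|$ be the weighted norm of $v$ plus the size of the coefficients of the $\alpha_j$.

\begin{theo}[del Pino--Kowalczyk--Pacard \cite{dPKP}]\label{theo:dkp}
Let $u\in\cM_{2k}$, $k\geq2$.
\begin{enumerate}
\item In a narrow sector about the $j$-th end, $u-H_j$ and its derivatives decay exponentially in $|x|$. In a closed sector containing no end direction, the same holds with a constant $\pm1$ in place of $H_j$.
\item Suppose $u$ is nondegenerate. For $\rho\geq1$ and $f\in L^2$ supported in $B_\rho$, the equation $L_u\varphi=f$ has a solution with affine asymptotics. It depends linearly on $f$, and $\|\varphi\|\leq Ce^{C\rho}\|f\|_{L^2}$, where $C=C(u)$.
\end{enumerate}
\end{theo}

Part (1) is \cite[Theorem 2.1]{dPKP} together with elliptic regularity. Part (2) is a weak form of the linear theory behind \cite[Theorem 2.2]{dPKP}: the operator $L_u$ maps an exponentially weighted $W^{2,2}$ space, augmented by the terms in the sum in \eqref{eq:affine}, onto the corresponding weighted $L^2$ space. The factor $e^{C\rho}$ bounds the weight on $B_\rho$.

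\section{Four-ended solutions}\label{sec:four}

In this section we use coordinates $(x,y)$ on $\RR^2$.

\begin{theo}[Kowalczyk--Liu--Pacard {\cite[Section 2]{KLP}}, Gui \cite{Gui}]\label{theo:klp}
There is a smooth family $U_\mu\in\cM_4$, $\mu\in\RR$, of nondegenerate solutions with the following properties.
\begin{enumerate}
\item $U_\mu$ is even in $x$ and in $y$, and $\partial_xU_\mu<0<\partial_yU_\mu$ when $x,y>0$.
\item The ends of $U_\mu$ have polar angles $\pm\theta(\mu)$ and $\pi\pm\theta(\mu)$, where $\theta:\RR\to(0,\pi/2)$ is smooth and onto.
\end{enumerate}
\end{theo}

The family is smooth in the sense of the moduli theory of \cite{dPKP}. In particular $\partial_\mu U_\mu$ is a Jacobi field with affine asymptotics, found by differentiating the positions of the ends. By the strong maximum principle, $\partial_xU_\mu<0$ on all of $\{x>0\}$ and $\partial_yU_\mu>0$ on all of $\{y>0\}$.

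The topology of the zero set is decided by the sign at the origin. Below, $U=U_\mu$ and $\theta=\theta(\mu)$.

\begin{lemm}\label{lemm:small.angle}
If $\theta<\pi/6$, then $U(0)<0$.
\end{lemm}
\begin{proof}
By the Hamiltonian identity (see \cite{Gui}), the integral
\[ \int_\RR \Big(\tfrac12U_x^2-\tfrac12U_y^2+W(U)\Big)\,dx \]
does not depend on $y$. As $y\to\infty$, each of the two upper ends contributes $\sigma\sin\theta$. At $y=0$ we have $U_y=0$, and $U$ rises from $-1$ to $U(0)$ and returns to $-1$. Therefore
\[ 2\sigma\sin\theta\geq\int_\RR\sqrt{2W(U)}\,|U_x|(x,0)\,dx=2\int_{-1}^{U(0)}\sqrt{2W}. \]
If $U(0)\geq0$, the right side is at least $\sigma$, and so $\sin\theta\geq\frac12$.
\end{proof}

\begin{lemm}\label{lemm:nonzero}
If $\theta<\pi/4$, then $U(0)\neq0$.
\end{lemm}
\begin{proof}
Put $V(x,y)=-U(y,x)$ and $w=U-V$. The function $V$ solves \eqref{eq:pde} and has the same symmetries and monotonicity as $U$. The function $w$ is invariant under the symmetries of the square. Since $\theta<\pi/4$, we have $U\to1$ at infinity in $\{|y|\geq|x|\}$ and $V\to-1$ at infinity in $\{|y|\leq|x|\}$. In particular $w\not\equiv0$.

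\begin{clai}
A component $D$ of $\{w\neq0\}$ that lies in $\{x>0\}$ is unbounded, and $w>0$ on it.
\end{clai}

We use the sliding method \cite{BN}. Suppose $w<0$ on $D$. By the limits just noted, $V-U\to0$ at infinity in $D$. Moreover, there is a compact set $K$ such that at each point of $D\setminus K$, the values $U$ and $V$ lie in the same one of the intervals $(-1,-1+\gamma)$ and $(1-\gamma,1)$. For $\tau\geq0$ set
\[ z_\tau(x,y)=V(x+\tau,y)-U(x,y)\quad\text{on }\overline D. \]
This is strictly decreasing in $\tau$, and it is negative on $\partial D$ when $\tau>0$. If $z_\tau$ is positive somewhere, it attains a positive maximum in $D$. At that point $\Delta z_\tau\leq0$, so by (H3) the point lies in $K$.

For large $\tau$ we have $z_\tau<0$ on $K\cap\overline D$, hence $z_\tau\leq0$ on $D$. Let $\tau_*$ be the least $\tau$ with $z_\tau\leq0$ on $D$. It is positive, because $z_0>0$ on $D$. Letting $\tau\uparrow\tau_*$, we find a zero of $z_{\tau_*}$ in $K\cap\overline D$, which must lie in $D$. The strong maximum principle gives $z_{\tau_*}\equiv0$, contradicting its sign on $\partial D$. If $D$ is bounded and $w>0$ on $D$, the same argument applies with $U$ and $V$ exchanged and $K=\overline D$. This proves the claim.

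Let $O=\{0\leq y\leq x\}$. If a component of $\{w\neq0\}\cap O$ misses one of the two sides of $O$, then reflecting it in the other side produces components of $\{w\neq0\}$ contained in $\{x>0\}$. Hence:
\begin{equation}\label{eq:both.sides}
\begin{gathered}
\text{a component of }\{w\neq0\}\cap O\text{ that is negative or bounded}\\
\text{meets both the $x$-axis and the diagonal.}
\end{gathered}
\end{equation}

Now suppose $U(0)=0$, so that $w(0)=0$. As $w$ solves a linear equation $\Delta w=c\,w$ with $c$ smooth, its leading term at the origin is a nonzero homogeneous harmonic polynomial. By symmetry this is a multiple of $\operatorname{Re}(x+iy)^{4m}$, with $m\geq1$. Choose angles $0<\phi_A<\frac{\pi}{8m}<\phi_B<\frac{\pi}{4m}$. Short initial segments of the rays with these angles lie in components $A$ and $B$ of $\{w\neq0\}\cap O$ of opposite signs.

Suppose $A$ is the negative one. By \eqref{eq:both.sides}, there is a simple arc in $A\cup\{0\}$ that starts along the ray $\phi_A$, ends on the diagonal, and otherwise lies in the interior of $O$. The component $B$ is trapped between this arc and the diagonal. So it is bounded and misses the axis, contradicting \eqref{eq:both.sides}. If $B$ is the negative one, an arc in $B\cup\{0\}$ ending on the axis traps $A$ in the same way.
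\end{proof}

\begin{prop}\label{prop:good}
For almost every $\omega\in(0,\pi/2)$ there is a nondegenerate $U\in\cM_4$, whose opposite ends are parallel and whose sectors have angles $\omega$ and $\pi-\omega$, such that:
\begin{enumerate}
\item $0$ is a regular value of $U$, and $\{U=0\}$ consists of two curves, each asymptotic to the two sides of one obtuse sector.
\item Let affine functions $\alpha,\alpha'$ be given on two adjacent ends, and let $f\in L^2$ be supported in $B_\rho$, $\rho\geq1$. Then $L_U\varphi=f$ has a solution with affine asymptotics that equal $\alpha,\alpha'$ on those ends. It is linear in the data, and
\[ \|\varphi\|\leq Ce^{C\rho}\|f\|_{L^2}+C(|\alpha|+|\alpha'|). \]
\end{enumerate}
\end{prop}

We call such angles $\omega$ \emph{good}.

\begin{proof}
By Sard's theorem we may assume that $\omega/2$ is a regular value of $\theta$. Start at a parameter where $\theta<\min\{\pi/6,\omega/2\}$, and move towards one where $\theta=\pi/4$. Until $\theta$ first reaches $\pi/4$, Lemmas \ref{lemm:small.angle} and \ref{lemm:nonzero} give $U_\mu(0)<0$. Along the way we pass a parameter with $\theta(\mu)=\omega/2$. Let $U$ be this solution.

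By monotonicity, $U<0$ on the $x$-axis. So each vertical half-line starting on that axis contains exactly one zero, and $\partial_yU\neq0$ there. The zero set is therefore a pair of graphs over the $x$-axis. They bound the sectors about the $y$-axis, whose angle is $\pi-\omega$. This is (1).

For (2), by Theorem \ref{theo:dkp} it is enough to realize arbitrary $\alpha,\alpha'$ by Jacobi fields. Translations give arbitrary constants, because adjacent ends are not parallel. The rotation field turns the two ends with equal angular velocities. The field $\partial_\mu U_\mu$ turns them with opposite angular velocities $\pm\theta'(\mu)\neq0$. These four fields suffice.
\end{proof}

\section{Adding distant lines}\label{sec:gluing}

\subsection{Networks}

Let $u\in\cM_{2k}$. A \emph{network over $u$} is the union $\cN$ of the $2k$ rays from the origin in the directions of the ends of $u$ and of $m\geq1$ lines that miss the origin. The \emph{foot} of a line is its point nearest to the origin. We call $\cN$ \emph{admissible} if:
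\begin{itemize}
\item no line is parallel to a ray or to another line;
\item no point except the origin lies on three of the rays and lines, and no foot lies on two;
\item at each crossing, one of the angles is good.
\end{itemize}
The set $\cV$ of \emph{vertices} consists of the origin and the crossings. The \emph{edges} are the components of $\cN\setminus\cV$. We orient $\cN$ in the direction of increasing $|x|$. Each edge then either leaves a vertex, or contains a foot and points away from it on both sides. At a crossing, two adjacent edges arrive and two leave.

The \emph{resolution} of $\cN$ is obtained by replacing a small neighborhood of each crossing by two disjoint arcs, one in each obtuse sector, each joining the two sides of its sector.

Suppose $0$ is a regular value of $u$. We say that $r$ is \emph{large for $u$} if $\{u=0\}$ meets every circle $\partial B_{r'}$, $r'\geq r$, transversally in $2k$ points. Such $r$ exist by Theorem \ref{theo:dkp}, and the $2k$ points correspond to the ends.

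\begin{prop}\label{prop:gluing}
Let $u\in\cM_{2k}$, $k\geq2$, be nondegenerate with $0$ as a regular value, and let $r$ be large for $u$. Let $\cN$ be an admissible network over $u$ with $m$ lines. There are $\kappa,c,C>0$ such that, for all large $R$, there is a nondegenerate $u_R\in\cM_{2k+2m}$ with the following properties.
\begin{enumerate}
\item $\|u_R-u\|_{C^1(B_{\kappa R})}\leq e^{-cR}$.
\item The directions of the ends of $u_R$ are within $e^{-cR}$ of those of the unbounded edges of $\cN$.
\item $E(u_R;B_{r'})\leq Cr'$ for all $r'\geq\kappa R$.
\item $0$ is a regular value of $u_R$. An orientation-preserving diffeomorphism from $\RR^2\setminus B_r$ to the complement of a small disk about the origin carries $\{u_R=0\}$ to the resolution of $\cN$, matching each zero on $\partial B_r$ with the corresponding ray.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. Constants $c,C$ may depend on $u$ and $\cN$. They do not depend on $R$, or on the parameter $\varepsilon$ introduced below.

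\subsection{The approximate solution}

All vertices have even degree. So there is a locally constant function $\sg:\RR^2\setminus R\cN\to\{\pm1\}$ that changes sign across each edge and, near the origin, agrees with the limits of $u$ in its sectors.

We assign a solution $U_p$ to each vertex $p$, and a line $\lambda_e$ parallel to $e$ to each edge $e$. At the origin take $U_0=u$; its ends determine $\lambda_e$ for the edges leaving the origin. If $e$ contains a foot, let $\lambda_e$ be the line containing $Re$. Then treat the crossings in order of increasing $|p|$. The two edges arriving at $p$ already have their lines. Move the solution of Proposition \ref{prop:good} rigidly so that two adjacent ends lie on these lines, and choose its sign according to $\sg$. This defines $U_p$. Its other two ends define $\lambda_e$ for the edges leaving $p$.

With these choices, $U_p(Rp+\cdot)$ and the offset of $\lambda_e$ from $Re$ are independent of $R$. Let $(s,t)$ be coordinates along and across $\lambda_e$, centered at a point $O(R)$ from the origin. Let $H_e=\pm H(t)$, with the sign dictated by $\sg$.

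Fix $\kappa>0$ so small that the disks $B_{8\kappa}(p)$, $p\in\cV$, are disjoint, contain no feet, and meet only the edges at their centers. Let $\zeta_p$ be a cutoff equal to $1$ on $B_{3\kappa R}(Rp)$ and supported in $B_{4\kappa R}(Rp)$, with $|\nabla^j\zeta_p|\leq C_jR^{-j}$.

Put $d(x)=\dist(x,R\cV)$. The unbounded edges have distinct directions. So for a small fixed $\tau>0$, the sets $\{\dist(\cdot,Re)<3\tau d\}$ are pairwise disjoint. Choose cutoffs $\chi_e$ on $\RR^2\setminus R\cV$ with
\begin{gather*}
\chi_e=1\text{ where }\dist(\cdot,Re)\leq\tau d,\qquad \chi_e=0\text{ where }\dist(\cdot,Re)\geq2\tau d,\\
|\nabla^j\chi_e|\leq C_jd^{-j}.
\end{gather*}
We take them to be dilates of fixed functions, and homogeneous of degree zero about $Rp$ in each $B_{4\kappa R}(Rp)$. Define
\[ \bar u=\sum_p\zeta_pU_p+\Big(1-\sum_p\zeta_p\Big)\Big(\sum_e\chi_eH_e+\Big(1-\sum_e\chi_e\Big)\sg\Big), \]
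and let $\cE=-\Delta\bar u+W'(\bar u)$. By Theorem \ref{theo:dkp}(1),
\begin{align}
\bar u&=U_p &&\text{on }B_{3\kappa R}(Rp),\label{eq:vertex}\\
|\nabla^j(\bar u-H_e)|&\leq Ce^{-cd} &&\text{on }\spt\chi_e,\ j\leq3,\label{eq:edge}\\
|1-\bar u^2|+|\nabla\bar u|+|\nabla^2\bar u|&\leq Ce^{-c\dist(\cdot,R\cN)} &&\text{on }\RR^2,\label{eq:face}\\
|\cE|+|\nabla\cE|&\leq Ce^{-c(R+|x|)} &&\text{on }\RR^2.\label{eq:error}
\end{align}

\subsection{The linearized problem}

Fix $K\geq4$ so that $B_{K/2}$ contains the feet and the disks $B_{4\kappa}(p)$. Fix $\delta>0$ small in terms of $W$ and the constant $c$ above. Let
\[ w(x)=e^{\delta(|x|-KR)_+},\qquad\|f\|_Y=\|wf\|_{L^2},\qquad\|v\|_X=\sum_{j\leq2}\|w\nabla^jv\|_{L^2}. \]
For an unbounded edge $e$, let $\eta_e=\xi(|x|/R)\chi_e$, where $\xi$ is a fixed cutoff vanishing on $[0,K-1]$ and equal to $1$ on $[K,\infty)$. Let $\widehat X$ be the direct sum of $X$ and the span of the functions $\eta_eH'(t)$ and $\eta_esH'(t)$. Its norm is the $X$-norm plus the size of the coefficients. Write $\bar L=-\Delta+W''(\bar u)$.

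\begin{lemm}\label{lemm:inverse}
For each sufficiently small $\varepsilon>0$ and all $R\geq R(\varepsilon)$, there is a linear map $G:Y\to\widehat X$ with $\|G\|\leq e^{C\varepsilon R}$ and $\|\bar LG-I\|\leq\frac14$.
\end{lemm}

\begin{proof}
Put $\rho=\varepsilon R$ and let $\|f\|_Y=1$. For fixed $\varepsilon$ and large $R$, powers of $R$ are dominated by $e^{c\rho}$. Below, $o(1)$ denotes a function whose $Y$-norm tends to zero as $R\to\infty$, uniformly in $f$.

\textbf{Step 1: Decomposition.} Let $A=10/\tau$. Let $I_e$ be the interval of those $s$ that correspond to points of $Re$ at distance at least $A\rho$ from its endpoints, and let
\[ Q_e=\{s\in I_e,\ |t|\leq4\rho\}. \]
If $\varepsilon$ is small, the $\rho$-neighborhood of $Q_e$ lies in $\{\chi_e=1\}\cap\{d\geq\rho\}$, and the disks $B_{2A\rho}(Rp)$ lie in $B_{\kappa R}(Rp)$. The sets $Q_e$ and these disks cover the $3\rho$-neighborhood of $R\cN$. Using characteristic functions, write
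\[ f=f_*+\sum_ef_e+\sum_pf_p. \]
Here $f_*$ vanishes within distance $3\rho$ of $R\cN$, $f_e$ is supported in $Q_e$, and $f_p$ is supported in $B_{2A\rho}(Rp)$.

\textbf{Step 2: Away from the network.} As $|\nabla\log w|\leq\delta$, the function $(-\Delta+W''(1))^{-1}f_*$ has bounded $X$-norm. Multiply it by a cutoff, with derivatives $O(\rho^{-1})$, that vanishes within distance $\rho$ of $R\cN$ and equals $1$ beyond distance $2\rho$. Call the result $\varphi_*$. By \eqref{eq:face}, $\bar L\varphi_*=f_*+o(1)$.

\textbf{Step 3: Along the edges.} Let $L_e=-\Delta+W''(H(t))$. Let $\Pi$ be the orthogonal projection onto $H'(t)$ on each line $\{s=\mathrm{const}\}$, and write $\Pi f_e=g_e(s)H'(t)$. The operator $-\partial_t^2+W''(H)$ is nonnegative, has kernel spanned by $H'$, and has a spectral gap. Hence $L_e+\Pi$ is coercive on $W^{1,2}(\RR^2)$. Conjugation by $w$ changes its quadratic form by $O(\delta)$, since $H'$ decays exponentially. Therefore
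\[ \psi_e=(L_e+\Pi)^{-1}(f_e-\Pi f_e) \]
has bounded $X$-norm. As $\Pi$ commutes with $L_e$, we have $\Pi\psi_e=0$ and $L_e\psi_e=f_e-g_eH'$.

Multiply $\psi_e$ by a cutoff, with derivatives $O(\rho^{-1})$, that equals $1$ on $Q_e$ and is supported in its $\rho$-neighborhood. Call the result $\varphi_e$. By \eqref{eq:edge} and the decay of $H'$,
\begin{equation}\label{eq:perp}
\bar L\varphi_e=f_e-\chi_eg_eH'+o(1).
\end{equation}

Next solve $-h_e''=g_e$, with $h_e=h_e'=0$ at the initial point of $I_e$, or at the foot if $e$ contains one. Thus $h_e$ is affine between $I_e$ and each endpoint of $Re$, and it vanishes there if $e$ leaves that endpoint. On $\{|s|\leq CR\}$ its $W^{2,2}$-norm is at most $R^C$. On an unbounded edge, integration from infinity shows that $h_e$ is an affine function plus a remainder. The coefficients, and the weighted $W^{2,2}$-norm of the remainder along the edge, are at most $R^C$.

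\textbf{Step 4: At the vertices.} For a function $h(s)$ put $[h]_e=\beta\chi_eh(s)H'(t)$, where now $\beta$ vanishes on $\{d\leq1\}$ and equals $1$ on $\{d\geq2\}$. We go through the vertices in order of increasing $|p|$. At each one we find a solution of $L_{U_p}\varphi_p=f_p$ with affine asymptotics $\alpha_{p,e}$. On $B_{4\kappa R}(Rp)$ it has the form
\[ \varphi_p=v_p+\sum_{e\text{ at }p}[\alpha_{p,e}]_e. \]
Once this is done at $p$, we put $\bar h_e=h_e+\alpha_{p,e}$ for the edges leaving $p$. For edges containing a foot we put $\bar h_e=h_e$.

At the origin, use Theorem \ref{theo:dkp}(2). At a crossing $p$, the functions $\bar h_e$ of the two arriving edges are already defined, and they are affine between $I_e$ and $Rp$. Prescribe these affine functions as $\alpha_{p,e}$, and use Proposition \ref{prop:good}(2). Passing from one vertex to the next multiplies the affine data by at most $CR$, and the number of vertices is fixed. So $\|\varphi_p\|\leq e^{C\rho}$ for all $p$.

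\textbf{Step 5: The error.} Put
\[ \varphi'=\sum_p\zeta_pv_p+\sum_e[\bar h_e]_e,\qquad Gf=\varphi_*+\sum_e\varphi_e+\varphi'. \]
Then $Gf$ is linear in $f$, belongs to $\widehat X$, and has norm at most $e^{C\rho}$. On $B_{3\kappa R}(Rp)$,
\[ \varphi'=\varphi_p+\sum_{e\text{ at }p}[\bar h_e-\alpha_{p,e}]_e. \]
Each $\bar h_e-\alpha_{p,e}$ vanishes between $I_e$ and $Rp$ and has second derivative $-g_e$. It is thus determined by $g_e$ alone, and its norm is at most $R^C$; the large factor $e^{C\rho}$ does not enter. By \eqref{eq:vertex} and \eqref{eq:edge}, on this disk
\begin{equation}\label{eq:par}
\bar L\varphi'=\sum_pf_p+\sum_e\chi_eg_eH'
\end{equation}
up to an error of norm $R^Ce^{-c\rho}$.

Outside these disks we have $d\geq c(R+|x|)$. There the decay of $v_p$, the estimate \eqref{eq:edge}, and the decay of $H'$ on $\spt\nabla\chi_e$ give \eqref{eq:par} up to an error of norm $e^{C\rho}e^{-cR}$. If $\varepsilon$ is small, both errors are $o(1)$. Adding \eqref{eq:perp}, \eqref{eq:par} and Step 2 gives $\bar LGf=f+o(1)$.
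\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Proposition \ref{prop:gluing}]
We let the ends move as in \cite{dPKP}. Given small numbers $a=(a_e,b_e)$ indexed by the unbounded edges, let $\Lambda_e$ be the time-one flow of the Killing field
\[ Z_e=(a_e+b_es)\partial_t-b_et\,\partial_s, \]
and set
\[ \Phi_a(x)=x+\sum_e\eta_e(x)(\Lambda_e(x)-x). \]
Then $|D\Phi_a-I|+|D^2\Phi_a|\leq C|a|$, so $\Phi_a$ is a diffeomorphism. It is the identity on $B_{(K-1)R}$, and a local isometry away from the sets $\spt\nabla\eta_e$. Let $\Delta_a$ be the Laplacian of the metric pulled back by $\Phi_a$, and define
\[ \cF(a,v)=-\Delta_a(\bar u+v)+W'(\bar u+v),\qquad v\in X. \]
If $\cF(a,v)=0$, then $(\bar u+v)\circ\Phi_a^{-1}$ solves \eqref{eq:pde}.

The function $(\Delta_a-\Delta)\bar u$ is supported in the sets $\spt\nabla\eta_e$. Outside $B_{KR}$, the derivatives of $\bar u$ decay on these sets like $e^{-c|x|}$, by \eqref{eq:face}. Also $X\subset L^\infty$ with a uniform constant. It follows that $\cF$ maps a fixed ball about $(0,0)$ smoothly into $Y$, with $\|D^2\cF\|\leq CR$. By \eqref{eq:error}, $\|\cF(0,0)\|_Y\leq e^{-cR}$.

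With $Z=\sum_e\eta_eZ_e$, we compute
\[ D\cF(0,0)(a,v)=\bar L(v-Z\cdot\nabla\bar u)+Z\cdot\nabla\cE. \]
By \eqref{eq:edge} and \eqref{eq:error}, this equals
\[ \bar L\Big(v-\sum_e\eta_e(a_e+b_es)\partial_tH_e\Big) \]
up to an error of $Y$-norm at most $e^{-cR}|a|$. Fix $\varepsilon$ so small that $C\varepsilon<c/4$. Lemma \ref{lemm:inverse} and a Neumann series then give a right inverse $G'$ of $D\cF(0,0)$ with norm at most $2e^{cR/4}$.

For large $R$, the map $y\mapsto y-\cF(G'y)$ is a contraction of the ball of radius $2e^{-cR}$ in $Y$. We obtain a zero $(a,v)$ of $\cF$ with $|a|+\|v\|_X\leq e^{-cR/2}$, at which $D\cF$ is still surjective. Put
\[ u_R=(\bar u+v)\circ\Phi_a^{-1}. \]
Elliptic estimates give $\|v\|_{C^1(\RR^2)}\leq e^{-cR}$, after decreasing $c$. Far out near each end, $\Phi_a$ is a rigid motion. So $u_R\in\cM_{2k+2m}$, and (2) holds. Item (1) follows from \eqref{eq:vertex}, and (3) follows from \eqref{eq:face} and the bound on $\|v\|_X$.

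For (4), note that $|\bar u|+|\nabla\bar u|\geq c$ everywhere. So the zero set of $\bar u+v$ is regular, and is a small normal graph over that of $\bar u$. Away from the vertices the latter follows the lines $\lambda_e$. Near the origin it is $\{u=0\}$, and near each crossing it is described by Proposition \ref{prop:good}(1).

It remains to check nondegeneracy. At a zero of $\cF$, the differential $D\cF$ takes values of the form $(L_{u_R}\varphi)\circ\Phi_a$. Here $\varphi$ is the corresponding variation of $u_R$, and it has at most polynomial growth in $W^{2,2}$ on unit disks. By surjectivity, every $f\in C_c^\infty$ equals $L_{u_R}\varphi$ for such a $\varphi$. If $\psi$ is an exponentially decaying Jacobi field, then $\int f\psi=\int\varphi\,L_{u_R}\psi=0$. Hence $\psi=0$.
\end{proof}

\section{Tangles}\label{sec:tangles}

\subsection{Two moves}

A \emph{tangle} in a closed disk or annulus is a compact one-dimensional submanifold that meets the boundary transversally, exactly in its own endpoints. If $T$ is a tangle in a disk $D$, its \emph{gaps} are the components of $\partial D\setminus T$. An arc in an annulus is a \emph{cup} if both of its endpoints are on the outer circle. Diffeomorphisms in this section preserve orientation.

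\begin{defi}
Let $T\subset D$ have at least four endpoints. Let $q_0,q_1,q_2,q_3$ be consecutive endpoints, and let $J$ be the gap between $q_1$ and $q_2$. A \emph{move} enlarges $(D,T)$ by attaching an annulus with one of the following tangles.
\begin{itemize}
\item \emph{Birth at $J$.} Every endpoint is continued to the outer circle. There is one cup, lying between the continuations of $q_1$ and $q_2$.
\item \emph{Join at $J$.} The points $q_1$ and $q_2$ are connected by an arc that cuts off $J$. Every other endpoint is continued to the outer circle. There are three cups, side by side, in the region between the continuations of $q_0$ and $q_3$ that borders the connecting arc.
\end{itemize}
\end{defi}

If $r$ is large for $u$, then $\{u=0\}\cap\overline B_r$ is a tangle. Its gaps correspond to the sectors between consecutive end directions.

\begin{lemm}\label{lemm:moves}
Let $u\in\cM_{2k}$, $k\geq2$.
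\begin{enumerate}
\item For almost every $\phi$, a line whose foot has polar angle $\phi$ gives an admissible network over $u$. Its resolution is a birth at the gap containing $\phi$.
\item Suppose that consecutive end directions of $u$ differ by less than $\pi/8$. Then every join is the resolution of an admissible network with two lines.
\end{enumerate}
\end{lemm}

\begin{proof}
We read the resolution with the radial function $|x|$. At a crossing, consider the angle between the two oriented edges that leave it. If this angle is acute, the obtuse sectors are the two lateral ones. Each arriving edge is then connected to the leaving edge of the \emph{other} line or ray, and the resolving arcs can be drawn with $|x|$ monotone. If the angle is obtuse, the two arriving edges are connected at a local maximum of $|x|$, and the two leaving edges at a local minimum. Each foot is a local minimum, and there are no other critical points.

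A line always crosses a ray at an acute angle in this sense, because its oriented direction has positive inner product with $x$. So with a single line the only critical point is its foot. Almost every $\phi$ makes the network admissible, and (1) follows.

For (2), let $\theta_0<\theta_1<\theta_2<\theta_3$ be the angles of the rays corresponding to $q_0,\ldots,q_3$. Choose
\[ \theta_0<\phi_1<\theta_1<\psi<\theta_2<\phi_2<\theta_3. \]
Let $P$ be the unit vector with angle $\psi$, and let $\ell_i$ be the line through $P$ orthogonal to the direction $\phi_i$. Since $|\psi-\phi_i|<\pi/4$, the foot of $\ell_i$ has angle $\phi_i$. For almost every $(\phi_1,\phi_2)$ the network is admissible.

The oriented directions of $\ell_1$ and $\ell_2$ at $P$ have angles $\phi_1+\pi/2$ and $\phi_2-\pi/2$. They form the angle $\pi-(\phi_2-\phi_1)$, which is obtuse. So the critical points are one maximum and one minimum near $P$, and the two feet.

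Between its foot and $P$, the line $\ell_i$ crosses only the ray $\theta_i$. This is the first crossing on that ray, since the other line meets it outside the unit disk. Hence the arc coming from the origin along the ray $\theta_i$ turns onto $\ell_i$ and runs to $P$. The two arcs meet at the maximum, and they cut off the gap between $q_1$ and $q_2$. The three minima give three cups. One is born between the arcs from $q_0$ and $q_1$, one just beyond the maximum, and one between the arcs from $q_2$ and $q_3$. This is a join.
\end{proof}

\subsection{The moves generate every noncompact curve system}

An infinite sequence of moves produces tangles $(D_0,T_0)\subset(D_1,T_1)\subset\cdots$. Their union is a plane together with a curve system in it.

\begin{prop}\label{prop:combinatorics}
Let $T_0\subset D_0$ be a tangle with at least four endpoints and no closed component, and let $\Gamma$ be a noncompact curve system. There is an infinite sequence of moves whose union is diffeomorphic to $(\RR^2,\Gamma)$.
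\end{prop}

\begin{proof}
Let $(D,T)$ be the tangle at some stage. A \emph{core} is a smooth closed disk $C\subset\intr D$, with $\partial C$ transverse to $T$, such that each component of $T\setminus\intr C$ is an arc with at least one endpoint on $\partial D$. Such an arc is a \emph{strand} if it reaches $\partial C$, and a \emph{spare} otherwise. The number of strands is even, and they divide $D\setminus C$ into \emph{sectors}. Each spare cuts off from $D$ a disk disjoint from $C$, which can contain only other spares. We say that it \emph{encloses} them.

We describe four operations, each using finitely many moves.

\emph{(a) Clearing a sector.} Suppose there are strands. Fix a sector, and let $\mathfrak s$ be the strand on its clockwise side. If the sector contains a spare, then the endpoint following $\mathfrak s$ counterclockwise on $\partial D$ belongs to a spare $\mathfrak a$ that is enclosed by no other. Perform a join at the gap between these two endpoints. Now $\mathfrak s$ and $\mathfrak a$ are parts of a single strand, which exits at the other endpoint of $\mathfrak a$. We say that $\mathfrak a$ has been \emph{absorbed}. The disk $C$ is still a core.

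The three new cups, and the spares that $\mathfrak a$ enclosed, lie on the clockwise side of the new strand. That side belongs to a different sector, because there are at least two strands. So the given sector has fewer spares than before. Repeating this, we empty it. Every spare of the sector that was enclosed by no other gets absorbed.

\emph{(b) Adding a minimum to the core.} Fix a component of $\partial C\setminus T$. The adjacent component of $D\setminus(C\cup T)$ borders some gap. Perform a birth at that gap. Connect $\partial C$ to the new cup by a path that avoids the tangle, and enlarge $C$ by a collar and a thin neighborhood of this path. The result is a core. The annulus added to $C$ contains arcs crossing it and one cup, in the prescribed position.

\emph{(c) Adding a maximum to the core.} Fix two consecutive strands and the sector between them. Clear it by (a), and then join the two strands. The resulting arc cuts off a disk adjacent to $C$ with no part of the tangle in its interior. Enlarge $C$ by a collar and a neighborhood of this disk. The result is a core. In the annulus added to $C$, the two chosen points of $\partial C$ are connected, and all other arcs cross the annulus.

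\emph{(d) Making the core contain the current disk.} Suppose there are strands, and let $D^*$ be the current disk. Call a spare \emph{old} if it meets $D^*$. A spare that misses $D^*$ cuts off a disk that misses $D^*$, so it encloses no old spare. Hence a sector with an old spare has an old spare enclosed by no other, and clearing that sector absorbs it. No old spares are ever created. After finitely many clearings, therefore, all spares miss $D^*$.

Remove from the resulting disk small neighborhoods of the disks cut off by the spares, and a thin collar of its boundary. What remains is a core $C'$ with $D^*\subset\intr C'$. Between $\partial C$ and $\partial C'$, the tangle consists only of arcs that cross the annulus.

We now choose the moves. Exhaust $\RR^2$ by smooth closed disks $\Delta_0\Subset\Delta_1\Subset\cdots$, with boundaries transverse to $\Gamma$. We require that $\Delta_0$ miss $\Gamma$ and that $\partial\Delta_n$ meet $\Gamma$ for $n\geq1$. This is possible because $\Gamma$ is unbounded. Let $C_0\subset\intr D_0$ be a small disk missing $T_0$. It is a core, since $T_0$ has no closed component.

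Suppose we have a core $C_n$ and a diffeomorphism $(C_n,T\cap C_n)\to(\Delta_n,\Gamma\cap\Delta_n)$. On the annulus $\Delta_{n+1}\setminus\intr\Delta_n$, choose a radial coordinate that restricts to a Morse function on $\Gamma$ with distinct critical values. Reproduce its minima and maxima, in order, by (b) and (c). The resulting core has strands, because $\partial\Delta_{n+1}$ meets $\Gamma$. Apply (d), and call the new core $C_{n+1}$. The diffeomorphism extends to $(C_{n+1},T\cap C_{n+1})\to(\Delta_{n+1},\Gamma\cap\Delta_{n+1})$.

There is a spare at every stage: the arcs of $T_0$ are spares, (b) removes none, and every join creates three. So each use of (d) involves at least one move, and the sequence of moves is infinite. By (d), the cores exhaust the union of the disks. The diffeomorphisms therefore combine to the required one.
\end{proof}

\section{Construction of the solutions}\label{sec:construction}

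\begin{proof}[Proof of Theorem \ref{theo:main}]
Suppose that the zero set of a bounded solution $u$ is compact. Then $1-u^2$ and $|\nabla u|$ decay exponentially, so the total energy is finite. Since $r^{-1}E(u;B_r)$ is nondecreasing, the energy vanishes. Thus $u\equiv\pm1$ and the zero set is empty. This proves that (2) implies (1).

Now let $\Gamma$ be noncompact. We construct $u$ in three steps.

\textbf{Step 1: The first solution.} Begin with a solution from Proposition \ref{prop:good}; its zero set consists of two arcs. Add single lines, one at a time, using Proposition \ref{prop:gluing} and Lemma \ref{lemm:moves}(1). Each step adds a pair of end directions that we may choose almost arbitrarily, and it changes the earlier directions as little as we wish. After finitely many steps we obtain a nondegenerate $u_0\in\cM_{2k_0}$, with $0$ as a regular value, whose consecutive end directions differ by less than $\pi/8$. Only births were used, so its zero set has no closed component.

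Let $r_0$ be large for $u_0$, and put $(D_0,T_0)=(\overline B_{r_0},\{u_0=0\}\cap\overline B_{r_0})$. Fix the sequence of moves $(D_j,T_j)$ that Proposition \ref{prop:combinatorics} provides for $\Gamma$. The energy of $u_0$ grows linearly, so there is $r_*\geq1$ with $E(u_0;B_r)\leq\frac12rF(r)$ for $r\geq r_*$.

\textbf{Step 2: The iteration.} We construct nondegenerate solutions $u_j\in\cM_{2k_j}$, and radii $r_j\geq r_{j-1}+1$ that are large for $u_j$, such that:
\begin{enumerate}
\item[(i)] $0$ is a regular value of $u_j$, and consecutive end directions differ by less than $\pi/8$;
\item[(ii)] a diffeomorphism $D_j\to\overline B_{r_j}$ carries $T_j$ to the zero set of $u_j$, and $\partial D_i$ to $\partial B_{r_i}$ for $i\leq j$;
\item[(iii)] $E(u_j;B_r)\leq(1-2^{-j-1})\,rF(r)$ for $r\geq r_*$.
\end{enumerate}
Suppose $u_j$ has been constructed. Choose $\epsilon_j>0$, with $\epsilon_j\leq\epsilon_{j-1}/2$ if $j\geq1$, so that the following holds. Every smooth function within $\epsilon_j$ of $u_j$ in $C^1(\overline B_{r_j})$ has a regular zero set in $\overline B_{r_j}$, transverse to the circles $\partial B_{r_i}$, $i\leq j$. Linear interpolation between two such functions then gives an isotopy of their zero sets that preserves these circles.

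By (i) and Lemma \ref{lemm:moves}, the next move is the resolution of an admissible network over $u_j$. Let $u_{j+1}$ be given by Proposition \ref{prop:gluing}, with $R$ so large that $\kappa R>r_j$ and
\[ \|u_{j+1}-u_j\|_{C^1(\overline B_{r_j})}\leq\epsilon_j/2. \]
For large $R$, items (2) and (4) of that proposition give (i) and (ii), with any sufficiently large $r_{j+1}$. For $r\leq\kappa R$, item (1) shows that the energies of $u_j$ and $u_{j+1}$ in $B_r$ differ by at most $CR^2e^{-cR}$. For $r\geq\kappa R$, item (3) gives $E(u_{j+1};B_r)\leq Cr$, with $C$ independent of $R$. As $F\geq1$ and $F\to\infty$, (iii) also holds once $R$ is large.

\textbf{Step 3: The limit.} The $u_j$ converge in $C^1_{\mathrm{loc}}$ to a solution $u$ with $|u|\leq1$, and $\|u-u_j\|_{C^1(\overline B_{r_j})}\leq\epsilon_j$ for every $j$. So $0$ is a regular value of $u$. The tangle that $\{u=0\}$ forms in each annulus $\overline B_{r_{j+1}}\setminus B_{r_j}$ is that of the corresponding move, with endpoints matched consistently along the circles. Gluing these identifications, we see that $(\RR^2,\{u=0\})$ is diffeomorphic to the union of the $(D_j,T_j)$, and hence to $(\RR^2,\Gamma)$. The energy bound follows from (iii).

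Finally, $\{u=0\}$ meets $\partial B_{r_j}$ in $2k_j$ points, and $k_j\to\infty$. If $u$ had finite Morse index, it would lie in some $\cM_{2k}$ by \cite{WW} and \cite[Section 3]{Man}. Its zero set would then meet all large circles in exactly $2k$ points. So the index is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:finite}]
Let $\Gamma_0$ be a compact curve system, and let $\Gamma$ be the union of $\Gamma_0$ and a line disjoint from it. Run the construction above for $\Gamma$. Stop at a stage $j$ at which $T_j$ has a core $C_n$ whose disk $\Delta_n$ contains $\Gamma_0$ in its interior. Outside a core there are only strands and spares. So the closed components of $T_j$ are exactly those inside $C_n$, and they correspond to $\Gamma_0$.

By (ii), we obtain an embedding of $\Delta_n$ in $\RR^2$ that carries $\Gamma_0$ to the union of the compact components of $\{u_j=0\}$. Any embedding of a closed disk extends to a diffeomorphism of the plane. The solution $u_j$ lies in $\cM_{2k_j}$, so its Morse index is finite by \cite[Theorem 2.8]{KLP}.
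\end{proof}

\end{document}
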